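\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\bS{\mathbf S}
\def\one{\mathbf 1}
\def\up{u_{\mathrm p}}
\def\wpp{w_{\mathrm p}}
\def\ep{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title[Modified wave operators with rough data]{Modified wave operators for the cubic nonlinear Schr\"odinger equation in one space dimension with rough scattering data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the final state problem for the one-dimensional cubic nonlinear Schr\"odinger equation, focusing or defocusing, for all scattering data with $\langle x\rangle^su_+\in L^2$ for some $s>0$. A logarithmic weight already suffices, and $\widehat{u_+}$ may be large and unbounded. The previously known range was $s>1/2$. The new range is optimal, since for generic $u_+\in L^2$ no solution has the prescribed asymptotics. Within a natural class, the solution is unique in the focusing case, and in the defocusing case when $\widehat{u_+}$ is bounded. In the defocusing case uniqueness fails for every $s<1/2$. The proof compares Jost solutions with an explicit model by means of a gradient estimate for harmonic functions.
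\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction}
This paper concerns the long-time behavior of the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\tfrac12\partial_x^2u=\lambda|u|^2u,\quad x\in\R,\quad t\in\R,\quad\lambda\in\R\setminus\{0\}.
\end{equation}
It is defocusing for $\lambda>0$ and focusing for $\lambda<0$. A \emph{solution} always means an element of $C(\R;L^2)\cap L^4_{\mathrm{loc}}(\R;L^\infty)$ satisfying the Duhamel formula. Each $u(0)\in L^2$ generates exactly one solution, which depends continuously on $u(0)$ and conserves the $L^2$-norm \cite{Tsu}.

The nonlinearity is of long-range type, so the asymptotic profile carries a logarithmic phase. Given a scattering datum $u_+\in L^2$, we write $\varphi=\widehat{u_+}$ and
\[
\up(t)=\mathcal M(t)\mathcal D(t)\wpp(t),\qquad \wpp(t)=e^{-i\lambda|\varphi|^2\log t}\varphi,
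\]
where $\mathcal M(t)\mathcal D(t)v(x)=(it)^{-1/2}e^{ix^2/(2t)}v(x/t)$. The final state problem (FSP) asks for a solution with
\begin{equation}\label{FSP}
\|u(t)-\up(t)\|_{L^2}\to0,\quad t\to\infty.
\end{equation}
The modified wave operator is then $W_+:u_+\mapsto u(0)$.

Ozawa \cite{Oza} solved the FSP for small data, and Carles \cite{Car} and Hayashi--Naumkin \cite{HN} refined his result. Ginibre--Velo \cite{GV} treated large analytic $\varphi$. Kawamoto--Mizutani \cite{KM} removed the size restriction for $\lambda>0$ and $u_+\in\F H^s$, $s>1$, also allowing a short-range perturbation of the nonlinearity. For $\lambda<0$ they assumed $|\lambda|\|\varphi\|_{L^\infty}^2<1$. The best result known to us is that of Shen--Wu \cite{SW}, which in one dimension covers both signs and all $u_+\in\F H^s$ with $s>1/2$.

The exponent $1/2$ is critical for the scaling of \eqref{NLS}. These works perturb around $\up$ and use the boundedness of $\varphi$, which is lost for $s\le1/2$. On the other hand, \eqref{FSP} makes sense for every $u_+\in L^2$. We determine here for which $s\ge0$ it can always be solved.

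\subsection{Main result}
For $\alpha\ge0$ let
\[
X^\alpha=\{f\in L^2(\R)\ |\ \log^\alpha(2+|x|)f\in L^2(\R)\}.
\]
Thus $X^0=L^2$, and $\F H^s\subset X^\alpha$ for all $s>0$ and $\alpha\ge0$. We call a solution \emph{regular} if its Zakharov--Shabat scattering data satisfy a Dini condition at almost every frequency. The precise definition is in Section \ref{ss_regular}.

\begin{theorem}\label{thm1}
Let $\lambda\neq0$ and $u_+\in X^\alpha$ with $\alpha>2$. In particular, $u_+$ may be any element of $\F H^s$ with any $s>0$.
\begin{itemize}
\item[(1)] There exists a regular solution to \eqref{NLS} satisfying \eqref{FSP}.
\item[(2)] If $\lambda<0$, or if $\varphi\in L^\infty$, there is exactly one such solution.
\item[(3)] Any solution with $u(0)\in X^{\alpha'}$ for some $\alpha'>1$ is regular. If $u_+\in\F H^s$ for some $s>0$, then any solution with $\|u(t)-\up(t)\|_{L^2}=O((\log t)^{-m})$ for some $m>2$ is also regular.
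\end{itemize}
By time reversal, the same holds for $t\to-\infty$.
\end{theorem}

\begin{remark}$ $
\begin{itemize}
\item[(1)] The operator $W_+$ is thus well defined on all of $X^\alpha$ if $\lambda<0$, and on $\{u_+\in X^\alpha\ |\ \varphi\in L^\infty\}$ if $\lambda>0$.
\item[(2)] For $s>1/2$, items (2) and (3) show that our solution is that of \cite{KM,SW}. They also show that it stays unique when the polynomial rate required there is relaxed to a logarithmic one.
\item[(3)] Unlike \cite{KM,SW}, we use the complete integrability of \eqref{NLS}. We do not treat the short-range perturbation of \cite{KM}, and we prove no rate of convergence for rough data.
\end{itemize}
\end{remark}

One would like to take $u_+\in L^2$ in Theorem \ref{thm1}. This is impossible, even if the solution is not required to be regular.

\begin{theorem}\label{thm2}
Let $\lambda\ne0$ and $0\le\alpha<1$. For all $u_+$ in a dense $G_\delta$ subset of $X^\alpha$, no solution to \eqref{NLS} satisfies \eqref{FSP}.
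\end{theorem}

Hence the FSP is solvable for all $u_+\in\F H^s$ if and only if $s>0$. The boundedness of $\varphi$ in Theorem \ref{thm1} (2) cannot be dropped either.

\begin{theorem}\label{thm3}
Let $\lambda>0$. There exist $u_+\in\bigcap_{s<1/2}\F H^s$ and distinct regular solutions $u_\theta$, $0\le\theta\le1$, with $u_\theta(0)\in\bigcap_{s<1/2}\F H^s$, all of which satisfy \eqref{FSP} for this $u_+$.
\end{theorem}

The proof also gives a result for the Cauchy problem.

\begin{corollary}\label{cor}
Let $\lambda>0$ and $u(0)\in X^\alpha$ with $\alpha>1$. Then \eqref{FSP} holds for some $u_+\in L^2$.
\end{corollary}

\begin{remark}[Some open problems]
We do not decide existence for $1\le\alpha\le2$, uniqueness among solutions that are not regular, or uniqueness for $\lambda>0$ and unbounded $\varphi\in H^{1/2}$.
\end{remark}

\subsection{Idea of the proof}
Fix a velocity $\xi$. Near $x=t\xi$, on the length scale $\sqrt t$, the solution should resemble a multiple of $e^{ix^2/(2t)}$. For this potential the Jost matrix $\widetilde M$ is given by parabolic cylinder functions, as in \cite{Its,DZ}. Let $M$ be the true Jost matrix. Then $N=M\widetilde M^{-1}$ is holomorphic in the upper half-plane. Its boundary values lie in a real form of the matrix algebra, up to an error controlled by the oscillation of the scattering data around $\xi$.

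A holomorphic function with nearly real boundary values has a small derivative. Integrating this derivative along the ray $\xi+iy$ links the height $y\sim t^{-1/2}$, where $M$ determines the local value of $u(t)$, to heights $y\sim1$, where $M$ can be computed from the distribution of mass. A Dini condition at the single point $\xi$ makes the integral converge. Conservation of mass then turns this almost everywhere information into $L^2$ convergence, and no uniform bound on the data is needed. The outcome is the Zakharov--Manakov formula \cite{ZM} for rough data, which we invert.

\subsection{Comparison with the Cauchy problem}
For $\lambda>0$, Deift--Zhou \cite{DZ} obtained the asymptotics for $u(0)\in H^1\cap\F H^1$. Recently Chen \cite{Chen} showed, again for $\lambda>0$, that modified scattering fails for some $u(0)\in L^2$. He also showed that the amplitude converges for every $u(0)\in L^2$, with a phase defined by an approximation procedure. The amplitude statement in Proposition \ref{key} (1) is therefore his when $\lambda>0$. Freezing the data at Lebesgue points, upgrading the convergence by the mass, the harmonic majorant in Lemma \ref{lemM}, and the use of small distant translates for a counterexample all appear in \cite{Chen}. The new points here are the explicit phase for rough data, the focusing case, and the consequences for the FSP.

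The defocusing scattering transform is known not to be injective on square-integrable potentials \cite[Lemma 17]{TT}, \cite[Example 6.1]{BD}. Our example consists of Riccati representatives of one Schr\"odinger potential, as in \cite{HMP}. Lemma \ref{inj} is a continuous analogue of uniqueness results in \cite{TT,ALMTW}. Solving an FSP by weak limits and mass conservation is an idea of Nakanishi \cite{Nak}.

\subsection{Organization of the paper}
Section 2 develops the scattering transform and proves the asymptotic formula. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section 3, and Theorems \ref{thm2} and \ref{thm3} in Sections 4 and 5.

\subsection{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the $L^2(\R)$-norm, $\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f\,dx$, and $\F H^s=\langle x\rangle^{-s}L^2$. The standard basis of $\C^2$ is $e_1,e_2$.
\item $\delta_hg=g(\cdot+h)-g$, $\ \ell(h)=\log(2+1/|h|)$, and $\eta_t(v)=\sup_{|h|\le t^{-2/3}}\|\delta_hv\|$.
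\item $P_z(\xi)=\pi^{-1}\Im z/|\xi-z|^2$ is the Poisson kernel of $\C_+$. We write $\mathcal H^p$ for the Hardy space of the disc, transplanted to $\C_+$ by the Cayley map.
\item For $v\in\C^2$ and a $2\times2$ matrix $N$,
\[
v^\#=\begin{pmatrix}\lambda\overline{v_2}\\ \overline{v_1}\end{pmatrix},\qquad
N^\natural=\begin{pmatrix}\overline{N_{22}}&\lambda\overline{N_{21}}\\ \lambda\overline{N_{12}}&\overline{N_{11}}\end{pmatrix}.
\]
\end{itemize}
Replacing $u$ by $|\lambda|^{1/2}u$, we assume from now on that $\lambda=\pm1$. Then $\mathbb A=\{N\ |\ N=N^\natural\}$ is a real algebra, and it consists of the matrices with columns $(v,v^\#)$.

\section{Preliminaries}
\subsection{The scattering transform}
This subsection is close to known material \cite{FT,TT,Chen}. We give proofs that cover both signs.

For $q\in L^2$ and $z\in\C_+$ with $y=\Im z$, the Jost solutions $m^\pm(x,z)$ are defined by
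\begin{equation}\label{ZS}
\partial_xm^+=\begin{pmatrix}0&q\\ \lambda\bar q&-iz\end{pmatrix}m^+,\qquad
\partial_xm^-=\begin{pmatrix}iz&q\\ \lambda\bar q&0\end{pmatrix}m^-,
\end{equation}
with $m^+(+\infty)=e_1$ and $m^-(-\infty)=e_2$. With $\G g(x)=\int_0^\infty e^{izh}g(x+h)dh$, the first problem reads
\begin{equation}\label{Volterra}
m_2^+=-\lambda\G(\bar qm_1^+),\qquad m_1^+=1-\int_x^\infty qm_2^+.
\end{equation}
Eliminating $m^+_2$ gives a Volterra equation whose kernel is dominated by a function of $L^1$-norm at most $\|q\|^2/y$. So $m^+$ is unique, holomorphic in $z$ and continuous in $q$, and $|m_1^+-1|\le e^{\|q\|^2/y}-1$. The same applies to $m^-$.

The function $a=\det(m^+,m^-)=m_1^+(-\infty)$ is independent of $x$. We have $m_1^+(x,z)=a[q\one_{(x,\infty)}](z)$, and
\begin{equation}\label{ainf}
a(iy)=1+\lambda\|q\|^2/y+o(1/y),\quad y\to\infty.
\end{equation}
Since $\partial_x(|m_1^+|^2-\lambda|m_2^+|^2)=-2\lambda y|m_2^+|^2$, and similarly for $m^-$, we obtain the following. If $\lambda=-1$, then $|m^\pm|\le1$ and $|a|\le1$. If $\lambda=1$, then $|m_1^+|^2-|m_2^+|^2\ge1$, $|m_2^-|^2-|m_1^-|^2\ge1$ and $|a|\ge1$.

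For $q\in L^1\cap L^2$, these functions are bounded and continuous on $\overline{\C_+}$. For real $z$ one defines $b(z)$ by
\[
m^-=a\,(m^+)^\#+b\,e^{izx}m^+,
\]
and $|a|^2-\lambda|b|^2=1$. Put $c=a$ if $\lambda=1$ and $c=1$ if $\lambda=-1$, and set
\[
\bS[q]=(\tau,\beta)=(a/c^2,\,b/c),\qquad M=c^{-1}(m^+,m^-).
\]
Then $\det M=\tau=a^{-\lambda}$, and $|\tau|\le1$ in $\C_+$. On $\R$ we have $|\bS|=1$ and
\begin{equation}\label{bdry}
M=\mu\Sigma,\qquad\mu=(m^+,(m^+)^\#)\in\mathbb A,\quad\det\mu=1,\qquad\Sigma=\frac1c\begin{pmatrix}1&be^{izx}\\0&a\end{pmatrix}.
\end{equation}
The three upper triangular entries of $\Sigma$ are $1$, $\tau$ and $\beta e^{izx}$, in an order depending on $\lambda$.

\begin{lemma}\label{lemS}
The map $\bS$ extends continuously from $L^2$ to $e_1+L^2$. For $q\in L^2$, its component $\tau$ is the boundary value of $a^{-\lambda}$, and
\begin{gather}
\int P_z|\bS-e_1|^2=2\Re(1-\tau(z)),\qquad\|\bS-e_1\|^2=2\pi\|q\|^2,\label{Planch}\\
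|\bS[q]-\bS[q\one_{[-B,B]}]|\le C\sum_\pm|\bS[q\one_{\{\pm x>B\}}]-e_1|\quad\text{a.e.}\label{trunc}
\end{gather}
If $u$ is a solution and $\bS[u(0)]=(\tau,\beta)$, then $\bS[u(t)]=(\tau,e^{-itz^2/2}\beta)$.
\end{lemma}

\begin{proof}
Let first $q\in L^1\cap L^2$. Since $|\bS-e_1|^2=2\Re(1-\tau)$, the first identity is Poisson's formula. The second follows on taking $z=iy$, $y\to\infty$, and using \eqref{ainf}.

If $q=q_1+q_2$ with $q_1$ supported to the left of $q_2$, multiplication of transfer matrices gives $a=a_2a_1+\lambda\overline{b_2}b_1$ and $b=\overline{a_2}b_1+b_2a_1$. For $\lambda=1$ this means
\[
\bS=\Big(1+\frac{\overline{b_2}}{a_2}\beta_1\Big)^{-1}\Big(\tau_1\tau_2,\ \frac{\overline{a_2}}{a_2}\beta_1+\beta_2\Big).
\]
For either sign it follows that $|\bS-\bS_1|\le C|\bS_2-e_1|$ and $|\bS-\bS_2|\le C|\bS_1-e_1|$. (These are trivial when the relevant $|\bS_j-e_1|$ exceeds $1/2$.) This proves \eqref{trunc}.

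If potentials supported in $[-B,B]$ converge in $L^2$, their data converge uniformly, hence in $L^2$ by \eqref{Planch}. Together with \eqref{Planch} and \eqref{trunc}, this gives the continuous extension, and both formulas pass to the limit. The evolution law is classical for Schwartz solutions \cite{FT} and extends by density.
\end{proof}

\begin{lemma}\label{lemM}
Let $q\in L^2$ and $x\in\R$. Then $M(x,\cdot)\in\mathcal H^2$, and its boundary values satisfy \eqref{bdry}. If $z\in\C_+$ and $\ep:=\int e^{-y|x'-x|/3}|q(x')|dx'\le1/4$, then, with an absolute constant $C$,
\begin{gather*}
|M(x,z)|^2+\int P_z|M(x,\cdot)|^2\le C,\qquad|M_{12}(x,z)|+|M_{21}(x,z)|\le C\ep,\\
|M_{21}(x,z)+\lambda M_{11}(x,z)\,\G\bar q(x)|\le C\ep^3.
\end{gather*}
\end{lemma}

\begin{proof}
Suppose $q\in L^1\cap L^2$. Let $\lambda=-1$. The first two bounds follow from $|m^\pm|\le1$ and \eqref{Volterra}. By \eqref{Volterra} again, the last quantity is at most
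\[
\iiint_{x<x_2<\min\{x_1,x_3\}}e^{-y(x_1-x+x_3-x_2)}\prod_{j=1}^3|q(x_j)|\,dx_j.
\]
This is at most $\ep^3$, because $x_1-x+x_3-x_2\ge\max_j(x_j-x)$.

Let $\lambda=1$, $f=m_2^+/m_1^+$ and $g=m_1^-/m_2^-$. Then $|f|,|g|\le1$, and the Riccati equation for $f$ reads
\begin{equation}\label{Ric}
f=-\G(\lambda\bar q-qf^2).
\end{equation}
Hence $|f(x')|\le2\int_0^\infty e^{-yh}|q(x'+h)|dh$ for all $x'$, and similarly for $g$. In particular $|f|,|g|\le2\ep$ at $x$. Inserting the bound for $f$ into \eqref{Ric} and estimating the triple integral in the same way gives $|f+\G\bar q|\le4\ep^3$ at $x$. Since
\[
M_{11}=\frac1{m_2^-(1-fg)},\quad M_{22}=\frac1{m_1^+(1-fg)},\quad M_{21}=fM_{11},\quad M_{12}=gM_{22},
\]
the pointwise bounds follow. On $\R$ we have
\[
|M_{11}|^2=\frac{1-|g|^2}{|1-fg|^2}\le\Re\frac{1+fg}{1-fg},
\]
and likewise for the other entries. The right side is a positive harmonic function whose value at $z$ is at most $5/3$. This gives the integral bound.

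For general $q$, apply this to $q\one_{[-n,n]}$. Since $\ep\le Cy^{-1/2}\|q\|$, the corresponding matrices $M_n(x,\cdot)$ are bounded in $\mathcal H^2$. On $\R$ we have $m^+=(a_+,-\lambda e^{-izx}\overline{b_+})$, where $a_+,b_+$ belong to the potential restricted to $(x,\infty)$. By Lemma \ref{lemS}, $\mu_n$ and $\Sigma_n$ therefore converge locally in measure; here we use that a nonzero bounded holomorphic function is nonzero a.e.\ on $\R$. So $M_n$ converges weakly in $L^2(P_i\,d\xi)$ to $\mu\Sigma$, and all assertions pass to the limit.
\end{proof}

\begin{lemma}\label{inj}
Let $q,q'\in L^2$ have the same data $(\tau,\beta)$, with $\tau$ outer. If $\lambda=1$, assume also $\operatorname{ess\,inf}_\R|\tau|>0$. Then $q=q'$.
\end{lemma}

\begin{proof}
Fix $x$. The matrix $N=M[q]M[q']^{-1}=\tau^{-1}M[q]\operatorname{adj}M[q']$ belongs to the Smirnov class and has boundary values $\mu(\mu')^{-1}\in\mathbb A$. These are unitary if $\lambda=-1$. They lie in $L^1(P_i\,d\xi)$ if $\lambda=1$, by Lemma \ref{lemM}. Thus $N\in\mathcal H^1$, and Poisson's formula gives $N=N^\natural$ in $\C_+$. Being holomorphic and antiholomorphic, $N$ is constant, and $N=I$ since both matrices tend to $I$ as $z\to i\infty$. So $q$ and $q'$ have the same $m^+$. As $m_1^+(x,iy)\neq0$ for large $y$, \eqref{ZS} gives $q=q'$.
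\end{proof}

\subsection{Regular data}\label{ss_regular}
For a measurable vector-valued function $g$ on $\R$, let
\[
\omega_g(\xi,y)=\Big(\int P_{iy}(h)\min\{1,|\delta_hg(\xi)|^2\}\,dh\Big)^{1/2}.
\]
We write $g\in\mathscr D$ if $\int_0^1\omega_g(\xi,y)\,dy/y<\infty$ for a.e.\ $\xi$. A solution is \emph{regular} if $\bS[u(0)]\in\mathscr D$.

A locally Lipschitz function of finitely many elements of $\mathscr D$ is again in $\mathscr D$. Moreover, $g\in\mathscr D$ provided that, for some $m>2$ and every $L$,
\begin{equation}\label{crit}
\int_{-L}^L\min\{1,|\delta_hg|^2\}\,d\xi\le C_L\,\ell(h)^{-m}\quad\text{for small }h.
\end{equation}
Indeed, \eqref{crit} gives $\int_{-L}^L\omega_g(\xi,y)^2d\xi\le C\ell(y)^{-m}$, and $\int_0^1\ell(y)^{-m/2}dy/y<\infty$.

\begin{lemma}\label{lemLip}
For $q\in L^2$, $B>0$ and $|h|\le1$, with $C$ depending only on $L$ and $\|q\|$,
\[
\int_{-L}^L|\delta_h\bS[q]|^2\le C|h|B^{3/2}+C\sum_\pm\int P_i\,|\bS[q\one_{\{\pm x>B\}}]-e_1|^2.
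\]
\end{lemma}

\begin{proof}
By \eqref{trunc} we may assume that $q$ is supported in $[-B,B]$. For real $z$, the functions $Y^+=(m_1^+,e^{izx}m_2^+)$ and $Y^-=(e^{-izx}m_1^-,m_2^-)$ solve
\[
\partial_xY=AY,\qquad A=\begin{pmatrix}0&qe^{-izx}\\ \lambda\bar qe^{izx}&0\end{pmatrix},
\]
with $Y^+(+\infty)=e_1$ and $Y^-(+\infty)=(b,a)$. For any solution $Y$,
\[
\det\big(Y(+\infty),\partial_z(b,a)\big)=\int\det\big(Y,(\partial_zA)Y^-\big)dx.
\]
Take $Y=Y^+,Y^-$ if $\lambda=1$, and $Y=Y^+,(Y^+)^\#$ if $\lambda=-1$. This yields
\[
|\partial_z\bS|\le C\int|xq(x)||M(x,z)|^2dx.
\]
Lemma \ref{lemM} at a point $iy$ with $y$ large now gives $\int_{-L-1}^{L+1}|\partial_z\bS|\le CB^{3/2}$. The claim follows since $|\delta_h\bS|\le2$.
\end{proof}

\subsection{Two explicit computations}
For $\gamma\in\C$ put $\kappa=\lambda|\gamma|^2$ and
\[
R(\gamma)=\frac{\sqrt{2\pi}\,e^{-\pi\kappa/2}}{\Gamma(1+i\kappa)}\,\gamma .
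\]
Then $1-\lambda|R(\gamma)|^2=e^{-2\pi\kappa}$, and $R$ is a diffeomorphism from $\C$ onto $\{r\ |\ \lambda|r|^2<1\}$. The next lemma is the classical description of the potential $e^{-i\pi/4}\gamma e^{ix^2/2}$.

\begin{lemma}\label{model}
There are $\C^2$-valued entire functions $\widetilde m^\pm(\zeta)$, bounded on $\overline{\C_+}$, such that on $\R$
\[
\det(\widetilde m^+,(\widetilde m^+)^\#)=1,\qquad e^{-\pi\kappa}\widetilde m^-=(\widetilde m^+)^\#+R(\gamma)e^{-i\zeta^2/2}\widetilde m^+.
\]
As $K\to\infty$, we have $\widetilde m_1^-(iK)=O(K^{-1})$ and
\begin{equation}\label{masym}
\widetilde m^+(iK)=e^{\pi\kappa/2}K^{i\kappa}\big(1+O(K^{-2}),\ -\lambda e^{i\pi/4}\bar\gamma K^{-1}+O(K^{-3})\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $D_\nu$ be the parabolic cylinder function \cite[Chapter 16]{WW} and $s=e^{-3\pi i/4}\zeta$. Set
\[
\Phi(\zeta)=e^{\pi\kappa/4}\big(D_{i\kappa}(s),-\lambda\bar\gamma D_{i\kappa-1}(s)\big),\qquad
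\Psi(\zeta)=\big(-\lambda\overline{\Phi_2(-\bar\zeta)},\overline{\Phi_1(-\bar\zeta)}\big),
\]
and $\widetilde m^+=e^{i\zeta^2/4}\Phi$, $\widetilde m^-=e^{-i\zeta^2/4}\Psi$.

For $|\arg s|\le\pi/2$ one has $e^{s^2/4}D_\nu(s)=s^\nu(1+O(s^{-2}))$. For $-3\pi/4\le\arg s\le-\pi/2$ there is an additional term $O(|s^{-\nu-1}e^{s^2/2}|)$, and $|e^{s^2/2}|\le1$ there. This gives the boundedness and the asymptotics.

By $D_\nu'=-\frac s2D_\nu+\nu D_{\nu-1}$ and $D_{\nu-1}'=\frac s2D_{\nu-1}-D_\nu$, the functions $\Phi$, $\Psi$ and $\Phi^\#$ solve on $\R$ the traceless system
\[
\partial_\zeta Y=-\begin{pmatrix}i\zeta/2&e^{-i\pi/4}\gamma\\ \lambda e^{i\pi/4}\bar\gamma&-i\zeta/2\end{pmatrix}Y.
\]
Letting $\zeta\to-\infty$ gives $\det(\Phi,\Phi^\#)=1$. Hence $\Psi=A_1\Phi^\#+A_2\Phi$ with constants $A_1,A_2$. Letting $\zeta\to i\infty$ gives $A_1=\det(\Phi,\Psi)=e^{\pi\kappa}$. Finally, $D_\nu(0)D_{\nu-1}(0)=\sqrt{\pi/2}/\Gamma(1-\nu)$ gives
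\[
A_2=\det(\Psi,\Phi^\#)=-2\lambda\overline{\Phi_1(0)\Phi_2(0)}=e^{\pi\kappa}R(\gamma).\qedhere
\]
\end{proof}

At a fixed height in $\C_+$, the coefficient $a$ of a slowly modulated wave depends only on the distribution of its mass.

\begin{lemma}\label{macro}
Let $z\in\C_+$, $\|v\|\le E$, $t\ge1$ and $\eta=\eta_t(v)+t^{-1/6}$. Let $J$ be a half-line or $\R$, and $q=\mathcal M(t)\mathcal D(t)(v\one_J)$. If $\eta$ is small enough, then
\[
a[q](z)=\exp\Big(-i\lambda\int_J\frac{|v(\xi)|^2}{\xi-z}\,d\xi+O(\eta)\Big).
\]
The smallness and the implied constant depend only on $z$ and $E$.
\end{lemma}

\begin{proof}
The average of $v(\cdot+h)$ over $0\le h\le t^{-2/3}$ is bounded by $t^{1/3}E$ and lies within $\eta_t(v)$ of $v$ in $L^2$. So $\|v\|_{L^2(I)}\le C\eta$ whenever $|I|=1/t$. Consequently, with $v_J=v\one_J$,
\[
\sup_x\|q\|_{L^2(x,x+1)}\le C\eta,\qquad\|\delta_{h/t}v_J\|\le C(1+h)\eta\quad(h>0).
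\]
For either sign, $f=m_2^+/m_1^+$ satisfies \eqref{Ric} as long as $m_1^+\ne0$, and $\partial_xm^+_1=qfm^+_1$. A continuity argument starting from $x=+\infty$ shows that $m_1^+\neq0$ and $|f|\le C\eta$ everywhere. Hence $\|f+\lambda\G\bar q\|\le C\eta^2$. Therefore $a=\exp(-\int qf)$, where
\[
-\int qf=\lambda\int_0^\infty e^{izh-ih^2/(2t)}\int e^{-ih\xi}v_J(\xi)\overline{v_J(\xi+h/t)}\,d\xi\,dh+O(\eta^2).
\]
Removing the shift $h/t$ and the factor $e^{-ih^2/(2t)}$ costs $O(\eta)$. Integrating in $h$ finishes the proof.
\end{proof}

\subsection{The asymptotic formula}
Let $\bS=(\tau,\beta)$ be measurable, with $|\bS|=1$ and
\[
\rho:=-\pi^{-1}\log|\tau|\in L^1(\R).
\]
Put $r=\beta$ if $\lambda=1$ and $r=\beta/\tau$ if $\lambda=-1$, which corresponds to $b/a$. Let $\gamma=R^{-1}(r)$, so that $|\gamma|^2=\rho$. Define
\[
\Lambda_\pm^d\rho(\xi)=\int_d^\infty\frac{\rho(\xi\pm h)}h\,dh+\rho(\xi)\log d,\quad d>0.
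\]

\begin{proposition}[Key asymptotic formula]\label{key}
Let $t_k\to\infty$ and $q_k=\mathcal M(t_k)\mathcal D(t_k)v_k\in L^2$. Write $\bS[q_k]=(\tau_k,e^{-it_kz^2/2}\beta_k)$ and $\bS_k=(\tau_k,\beta_k)$. Assume
\[
\|\bS_k-\bS\|\le t_k^{-1},\qquad\|q_k\|^2\to\int\rho.
\]
\begin{itemize}
\item[(1)] We have $|v_k|\to\sqrt\rho$ in $L^2$ and $\eta_{t_k}(v_k)\to0$.
\item[(2)] If $\bS\in\mathscr D$, then $\varphi:=\gamma\lim_{d\to0}e^{-2i\lambda\Lambda^d_+\rho}$ exists a.e., and
\[
\|v_k-e^{-i\lambda\rho\log t_k}\varphi\|\to0.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $v_k^*$ be the centered maximal function of $v_k$, and put
\[
\mathcal A_Kv_k(\xi)=K\int_0^\infty e^{-Kx}v_k(\xi+x/\sqrt{t_k})\,dx.
\]

\emph{Step 1: comparison with the model.} Fix $L\ge1$ and a Lebesgue point $\xi$ of $\bS$ and $\rho$ with $\tau(\xi)\neq0$. Consider only those $k$ for which $v_k^*(\xi)\le L$, assuming there are infinitely many. Constants may depend on $\xi$ and $L$, and $o(1)$ refers to $k\to\infty$. Write $t=t_k$, and let
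\[
Q_k(x)=\sqrt t\,e^{-it\xi^2/2-i\sqrt t\,\xi x}q_k(t\xi+\sqrt t\,x)=e^{-i\pi/4}e^{ix^2/2}v_k(\xi+x/\sqrt t).
\]
By the translation, modulation, dilation and phase symmetries of \eqref{ZS},
\[
\bS[Q_k](\zeta)=\big(\tau_k(\xi+\zeta/\sqrt t),\ e^{-i\zeta^2/2}\beta_k(\xi+\zeta/\sqrt t)\big).
\]
Let $M_k(\zeta)=M[Q_k](0,\zeta)$. At $\zeta=iK$, the quantity $\ep$ of Lemma \ref{lemM} is at most $6L/K$. So that lemma applies for all $K\ge K_0:=24L$.

Take Lemma \ref{model} with $\gamma(\xi)$, so that $\kappa=\lambda\rho(\xi)$. Let $a_0=\tau(\xi)^{-\lambda}$, and let $c_0=a_0$ if $\lambda=1$ and $c_0=1$ otherwise. The matrix
\[
\widetilde M=c_0^{-1}(\widetilde m^+,\ a_0e^{-\pi\kappa}\widetilde m^-)
\]
is bounded on $\overline{\C_+}$ and has determinant $\tau(\xi)$. On $\R$ it equals $\widetilde\mu\widetilde\Sigma$, where $\widetilde\mu\in\mathbb A$, $\det\widetilde\mu=1$, and $\widetilde\Sigma$ is the matrix of \eqref{bdry} built from $(\tau(\xi),e^{-i\zeta^2/2}\beta(\xi))$.

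Put $N_k=M_k\widetilde M^{-1}\in\mathcal H^2$. We claim that on $\R$
\begin{equation}\label{real}
|N_k-N_k^\natural|\le C|M_k|\,|\bS_k(\xi+\zeta/\sqrt t)-\bS(\xi)|.
\end{equation}
This is trivial where the last factor is at least $|\tau(\xi)|/2$. Elsewhere $|\mu_k|=|M_k\Sigma_k^{-1}|\le C|M_k|$, and \eqref{real} follows from
\[
N_k=\mu_k\widetilde\mu^{-1}+\mu_k(\Sigma_k-\widetilde\Sigma)\widetilde M^{-1},\qquad\mu_k\widetilde\mu^{-1}\in\mathbb A.
\]

The harmonic function $N_k-N_k^\natural$ is the Poisson integral of its boundary values. Its $\partial_\zeta$-derivative is $N_k'$, and $|\partial_\zeta P_\zeta|\le P_\zeta/\Im\zeta$. Also $\det N_k=\tau_k(\xi+\zeta/\sqrt t)/\tau(\xi)$. By \eqref{real}, the Cauchy--Schwarz inequality and Lemma \ref{lemM}, we get at $\zeta=iK$, for all $K\ge K_0$,
\begin{equation}\label{grad}
|N_k-N_k^\natural|+K|N_k'|+|\det N_k-1|\le C\omega_k(K/\sqrt t),
\end{equation}
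where $\omega_k(y)=\omega_{\bS}(\xi,y)+t^{-1}y^{-1/2}$. The right side of \eqref{grad} tends to zero locally uniformly in $K$. So $N_k(iK)-N_k(iK')=o(1)$ for fixed $K,K'\ge K_0$.

By Lemmas \ref{lemM} and \ref{model}, $N_k(iK')$ is bounded and its off-diagonal entries are $O(1/K')$, uniformly in $k$. Letting $K'\to\infty$ and using \eqref{grad} again, we find numbers $\nu_k$ with $|\nu_k|=1$ such that
\[
N_k(iK)=\operatorname{diag}(\nu_k,\overline{\nu_k})+o(1)\quad\text{for each }K\ge K_0.
\]
The first column of $M_k(iK)$ is thus $c_0^{-1}(\nu_k\widetilde m_1^+,\overline{\nu_k}\widetilde m_2^+)(iK)+o(1)$. At $\zeta=iK$ we also have
\[
\G\overline{Q_k}(0)=e^{i\pi/4}K^{-1}\overline{\mathcal A_Kv_k(\xi)}+O(K^{-3}).
\]
Inserting these and \eqref{masym} into the last bound of Lemma \ref{lemM} gives
\begin{equation}\label{local}
\limsup_k|\mathcal A_Kv_k(\xi)-\nu_k^2\gamma(\xi)|\le CK^{-2},\quad K\ge K_0.
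\end{equation}

\emph{Step 2: proof of (1).} Let $\Delta_{k,K}=\big||\mathcal A_Kv_k|-\sqrt\rho\big|$, and write $\operatorname{Lim}$ for $\lim_{K\to\infty}\limsup_{k\to\infty}$. By \eqref{local}, $\operatorname{Lim}\one_{\{v_k^*\le L\}}\Delta_{k,K}=0$ a.e., for each $L$. Moreover $|\{v_k^*>L\}|\le CL^{-2}$ by the maximal inequality. Since $\rho\in L^1$, Fatou's lemma and dominated convergence give
\begin{equation}\label{meas}
\operatorname{Lim}\|\min\{\sqrt\rho,\Delta_{k,K}\}\|=0.
\end{equation}
Now $|\mathcal A_Kv_k|\ge\sqrt\rho-\min\{\sqrt\rho,\Delta_{k,K}\}$, while $\|\mathcal A_Kv_k\|\le\|v_k\|\to\|\sqrt\rho\|$. Expanding the square, we obtain $\operatorname{Lim}\|\Delta_{k,K}\|=0$.

The symbol $\sigma(p)=(1-ip/(K\sqrt{t_k}))^{-1}$ of $\mathcal A_K$ satisfies $|\sigma|^2+|1-\sigma|^2=1$. Hence
\begin{equation}\label{smooth}
\operatorname{Lim}\|v_k-\mathcal A_Kv_k\|^2=\operatorname{Lim}\big(\|v_k\|^2-\|\mathcal A_Kv_k\|^2\big)=0.
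\end{equation}
Since $\|\delta_h\mathcal A_Kv_k\|\le|h|K\sqrt{t_k}\,\|v_k\|$, both assertions of (1) follow.

\emph{Step 3: the phase.} We return to Step 1, at a point where also $\int_0^1\omega_{\bS}(\xi,y)\,dy/y<\infty$. For fixed $0<d<1$, integrating \eqref{grad} over $K_0\le K\le d\sqrt t$ gives
\[
|\nu_k-(N_k)_{11}(id\sqrt t)|\le C\int_0^d\omega_{\bS}(\xi,y)\frac{dy}y+o(1).
\]
By \eqref{masym},
\[
(N_k)_{11}(id\sqrt t)=c_0e^{-\pi\kappa/2}(d\sqrt t)^{-i\kappa}(M_k)_{11}(id\sqrt t)+o(1),
\]
and by the symmetries used above,
\[
(M_k)_{11}(id\sqrt t)=\frac{a[q_k\one_{(t\xi,\infty)}](\xi+id)}{c[q_k](\xi+id)}.
\]
Here $1/c[q_k]$ is $1$ or $\tau_k$, so $c_0/c[q_k](\xi+id)=1+O(\omega_k(d))$. By (1) and Lemma \ref{macro}, the numerator converges to
\[
\exp\Big(-i\lambda\int_0^\infty\frac{\rho(\xi+h)}{h-id}\,dh\Big).
\]
The kernel $(h-id)^{-1}-h^{-1}\one_{\{h>d\}}$ on $(0,\infty)$ is $O(d/(h^2+d^2))$ and has integral $i\pi/2$. As $\xi$ is a Lebesgue point of $\rho$, we conclude that
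\begin{equation}\label{phase}
\lim_{d\to0}\limsup_k\big|\nu_kt_k^{i\kappa/2}-e^{-i\lambda\Lambda_+^d\rho(\xi)}\big|=0.
\end{equation}

By Fatou's lemma, $\liminf_kv_k^*(\xi)<\infty$ a.e. So \eqref{phase} applies, with some $L$, at a.e.\ $\xi$, and the limit defining $\varphi$ exists by Cauchy's criterion. Put $\Delta'_{k,K}=|\mathcal A_Kv_k-e^{-i\lambda\rho\log t_k}\varphi|$. By \eqref{local} and \eqref{phase}, the proof of \eqref{meas} applies to $\Delta'_{k,K}$. Since
\[
\Delta'_{k,K}\le\min\{2\sqrt\rho,\Delta'_{k,K}\}+\Delta_{k,K},
\]
we get $\operatorname{Lim}\|\Delta'_{k,K}\|=0$. With \eqref{smooth}, this proves (2).
\end{proof}

\section{Proof of Theorem \ref{thm1}}
We begin with two lemmas about the prescribed profile. If $u_+\in X^\alpha$, splitting the $x$-axis at $|x|=|h|^{-1/2}$ in Plancherel's formula gives
\begin{equation}\label{mod}
\|\delta_h\varphi\|\le C\ell(h)^{-\alpha},\quad|h|\le1.
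\end{equation}

\begin{lemma}\label{lemLam}
Let $u_+\in X^\alpha$ with $\alpha>2$, and $\rho=|\varphi|^2$. Then $\Lambda_\pm\rho=\lim_{d\to0}\Lambda_\pm^d\rho$ exists a.e., and $\varphi,\Lambda_\pm\rho\in\mathscr D$.
\end{lemma}

\begin{proof}
We have $\Lambda_\pm\rho=2\Re(\bar\varphi F_1)+F_2+F_3$, where
\[
F_1=\int_0^1\delta_{\pm h'}\varphi\,\frac{dh'}{h'},\quad F_2=\int_0^1|\delta_{\pm h'}\varphi|^2\frac{dh'}{h'},\quad F_3=\int_1^\infty\rho(\cdot\pm h')\frac{dh'}{h'}.
\]
These integrals converge absolutely a.e.\ by \eqref{mod}. Moreover
\begin{gather*}
\|\delta_hF_1\|\le C\int_0^1\min\{\ell(h)^{-\alpha},\ell(h')^{-\alpha}\}\frac{dh'}{h'}\le C\ell(h)^{1-\alpha},\\
\|\delta_hF_2\|_{L^1}\le C\|\delta_h\varphi\|\int_0^1\|\delta_{h'}\varphi\|\frac{dh'}{h'}\le C\ell(h)^{-\alpha},\qquad\|\delta_hF_3\|_{L^1}\le C|h|.
\end{gather*}
Since $2(\alpha-1)>2$ and $\min\{1,x^2\}\le|x|$, each of $\varphi,F_1,F_2,F_3$ satisfies \eqref{crit}.
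\end{proof}

\begin{lemma}\label{lemId}
Let $u_+\in L^2$ satisfy $\liminf_{t\to\infty}\eta_t(\wpp(t))=0$, and let $u$ be any solution satisfying \eqref{FSP}. Then the first component of $\bS[u(0)]$ is the outer function
\begin{equation}\label{outer}
\tau(z)=\exp\Big(i\int\frac{|\varphi(\xi)|^2}{\xi-z}\,d\xi\Big).
\end{equation}
Moreover, Proposition \ref{key} applies to $q_k=u(t_k)$ for every sequence $t_k\to\infty$, with $\bS=\bS[u(0)]$ and $\rho=|\varphi|^2$.
\end{lemma}

\begin{proof}
Write $u(t)=\mathcal M(t)\mathcal D(t)v(t)$, so that $\|v(t)-\wpp(t)\|\to0$. Then $|v(t)|^2\to|\varphi|^2$ in $L^1$, and $\eta_t(v(t))\to0$ along a sequence. Since $\tau$ is conserved, Lemma \ref{macro} with $J=\R$ gives \eqref{outer}. Hence $|\tau|=e^{-\pi|\varphi|^2}$ on $\R$. Finally, $\|u(t)\|=\|\varphi\|$ by \eqref{FSP} and conservation of mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} (1)]
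Let $\rho=|\varphi|^2$ and define $\tau$ by \eqref{outer}. Its boundary value is $\exp(-\pi\rho+i\Lambda_+\rho-i\Lambda_-\rho)$. Put
\begin{equation}\label{data}
\gamma=\varphi\,e^{2i\lambda\Lambda_+\rho},\qquad
\beta=\begin{cases}R(\gamma),&\lambda=1,\\ \tau R(\gamma),&\lambda=-1.\end{cases}
\end{equation}
Then $\bS=(\tau,\beta)$ has modulus one and is a smooth function of $(\varphi,\Lambda_+\rho,\Lambda_-\rho)$. So $\bS\in\mathscr D$ by Lemma \ref{lemLam}. The proof of \eqref{Planch} gives $\|\bS-e_1\|^2=2\pi\int\rho$.

We use the classical inverse scattering theorem \cite{BC,FT,Zhou}: every Schwartz function $r$ with $\sup\lambda|r|^2<1$ equals $b/a$ for a Schwartz potential whose coefficient $a$ has no zeros in $\overline{\C_+}$. Choose $\gamma_n\in C_c^\infty$ with $\gamma_n\to\gamma$ in $L^2$, and let $u_n(0)$ be such a potential for $r=R(\gamma_n)$. Its function $\tau_n$ is given by \eqref{outer} with $\gamma_n$ in place of $\varphi$. Hence $\|u_n(0)\|=\|\gamma_n\|$ by \eqref{ainf}. By the weak $(1,1)$ bound for the Hilbert transform, $\bS[u_n(0)]\to\bS$ in measure. The norms $\|\bS[u_n(0)]-e_1\|$ converge to $\|\bS-e_1\|$, so the convergence holds in $L^2$.

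Let $u_n$ be the corresponding solutions. We claim that
\begin{equation}\label{unif}
\lim_{t\to\infty}\limsup_{n\to\infty}\|u_n(t)-\up(t)\|=0.
\end{equation}
Otherwise there are $t_k\to\infty$ and $n_k\to\infty$ such that $\|\bS[u_{n_k}(0)]-\bS\|\le t_k^{-1}$ and $\|u_{n_k}(t_k)-\up(t_k)\|$ stays away from zero. This contradicts Proposition \ref{key} (2).

It remains to pass to the limit, using the weak continuity of the flow (cf.\ \cite{GM}). The $u_n$ are bounded in $L^\infty_tL^2_x\cap L^4_{t,\mathrm{loc}}L^\infty_x$ by the $L^2$ theory. So $|u_n|^2u_n$ is bounded in $L^2_{t,\mathrm{loc}}L^2_x$, and Kato's smoothing estimate bounds $u_n$ in $L^2_{t,\mathrm{loc}}H^{1/2}_{x,\mathrm{loc}}$. By the Aubin--Lions and Arzel\`a--Ascoli theorems, a subsequence converges to some $u$ in $L^2_{\mathrm{loc}}(\R^2)$, with $u_n(t)\rightharpoonup u(t)$ for every $t$. The limit obeys the same bounds and the Duhamel formula, so it is a solution.

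By \eqref{unif} and weak lower semicontinuity, $u$ satisfies \eqref{FSP}. In particular $\|u(0)\|=\|\varphi\|=\lim\|u_n(0)\|$, so $u_n(0)\to u(0)$ strongly. Lemma \ref{lemS} gives $\bS[u(0)]=\bS$, and $u$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} (2)]
With $\rho=|\varphi|^2$, we have
\begin{equation}\label{wmod}
|\delta_h\wpp(t)|\le|\delta_h\varphi|+|\varphi|\min\{2,|\delta_h\rho|\log t\}.
\end{equation}
By \eqref{mod}, $\|\delta_h\rho\|_{L^1}\log t\to0$ uniformly for $|h|\le t^{-2/3}$. Hence $\eta_t(\wpp(t))\to0$.

Let $u$ be a regular solution satisfying \eqref{FSP}. By Lemma \ref{lemId}, its $\tau$ is given by \eqref{outer}. By Proposition \ref{key} (2), its $\beta$ is given by \eqref{data}. So $\bS[u(0)]$ is determined by $\varphi$. Since $|\tau|=e^{-\pi|\varphi|^2}$, Lemma \ref{inj} applies and determines $u(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} (3)]
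If $u(0)\in X^{\alpha'}$, apply Lemma \ref{lemLip} with $B=|h|^{-1/2}$ and use \eqref{Planch}. This gives \eqref{crit} with exponent $2\alpha'>2$.

In the second case, $\varphi\in L^p$ for some $p>2$. So \eqref{wmod} and H\"older's inequality show that $\eta_t(\wpp(t))$ decays like a power of $t$. Writing $u(t)=\mathcal M(t)\mathcal D(t)v(t)$, we get $\eta_t(v(t))\le C(\log t)^{-m}$. By \eqref{Planch} and Lemma \ref{macro} with $J=\{\pm\xi>t\}$,
\[
\int P_i\,|\bS[u(t)\one_{\{\pm x>t^2\}}]-e_1|^2\le C(\log t)^{-m}.
\]
Apply Lemma \ref{lemLip} to $u(t)$ with $t=|h|^{-1/6}$ and $B=t^2$. Removing the factor $e^{-itz^2/2}$ from $\bS[u(t)]$ costs $O(t|h|)$ on $[-L,L]$. Thus $\bS[u(0)]$ satisfies \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\lambda=1$, the trace formula $\|q\|^2=-\pi^{-1}\int\log|\tau|$ holds for every $q\in L^2$ (see \cite[Proposition 4.10]{BG} and \cite[Section 1.3]{Chen}). The solution is regular by Theorem \ref{thm1} (3). So Proposition \ref{key} (2) applies to $u(t_k)$ for every sequence $t_k\to\infty$.
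\end{proof}

\section{Proof of Theorem \ref{thm2}}
Put $j(u_+,t)=\eta_t(\wpp(t))$. For fixed $t$ this is continuous in $u_+\in L^2$. Lemma \ref{lemId} and Proposition \ref{key} (1) give the following obstruction: if $\liminf_{t\to\infty}j(u_+,t)=0$ and some solution satisfies \eqref{FSP}, then $j(u_+,t)\to0$.

Consider the open subsets of $X^\alpha$
\begin{align*}
U_n&=\{u_+\ |\ j(u_+,t)<1/n\text{ for some }t>n\},\\
V_n&=\{u_+\ |\ j(u_+,t)>\|u_+\|\text{ for some }t>n\}.
\end{align*}
If $u_+\in\bigcap_n(U_n\cap V_n)$, then $u_+\ne0$, $\liminf j=0$ and $\limsup j\ge\|u_+\|$. So the FSP has no solution. By Baire's theorem it suffices to show that $U_n$ and $V_n$ are dense. The set $U_n$ contains all Schwartz functions.

For $V_n$, let $\varphi_0\neq0$ be a Schwartz function and $\rho_0=|\varphi_0|^2$. Fix $\alpha<\alpha'<1$ and set
\[
\varphi_t(\xi)=\varphi_0(\xi)(1+\ep\cos t\xi),\qquad\ep=(\log t)^{-\alpha'},\qquad T=\ep\log t.
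\]
The function $\F^{-1}(\varphi_t-\varphi_0)$ consists of two translates of $\frac\ep2\F^{-1}\varphi_0$ by $\pm t$. Its $X^\alpha$-norm is therefore $O(\ep\log^\alpha t)$, which tends to zero.

Let $w=e^{-i\lambda|\varphi_t|^2\log t}\varphi_t$ and $h=\pi/t$. Since $\delta_h|\varphi_t|^2=-4\ep\rho_0\cos t\xi+O(1/t)$ uniformly in $\xi$,
\[
\int w(\xi+h)\overline{w(\xi)}\,d\xi=\int\rho_0e^{4i\lambda T\rho_0\cos t\xi}d\xi+o(1)=\int\rho_0J_0(4T\rho_0)\,d\xi+o(1),
\]
where $J_0$ is the Bessel function. In the last step we averaged over the periods of $\cos t\xi$, with an error $O(T/t)$. Since $T\to\infty$, the right side tends to zero. Thus $\|\delta_hw\|^2\to2\|\varphi_0\|^2$, while $\|\varphi_t\|\to\|\varphi_0\|$. So $\F^{-1}\varphi_t\in V_n$ for large $t$, and $V_n$ is dense.\qed

\section{Proof of Theorem \ref{thm3}}
Let $\lambda=1$. For $0\le\theta\le1$ and $\theta'=1-\theta$, define
\[
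q_\theta(x)=\frac{\theta}{1+\theta x}\quad(x>0),\qquad q_\theta(x)=-\frac{\theta'}{1+\theta'|x|}\quad(x<0).
\]
These potentials are distinct, belong to $\F H^s$ for all $s<1/2$, and satisfy $\|q_\theta\|^2=\theta+\theta'=1$. Since $\partial_xq_\theta=-q_\theta^2$ for $x\ne0$, one checks in \eqref{ZS} that
\[
m^+=\Big(1+\frac{iq_\theta}z,\,-\frac{iq_\theta}z\Big)\ \ (x>0),\qquad m^-=\Big(\frac{iq_\theta}z,\,1-\frac{iq_\theta}z\Big)\ \ (x<0).
\]
Evaluating at $x=0$ and using \eqref{bdry}, we find
\[
a=\det(m^+,m^-)=1+\frac iz,\qquad b=\det(m^-,(m^+)^\#)=-\frac iz.
\]
Thus
\[
\bS[q_\theta]=\Big(\frac z{z+i},\frac{-i}{z+i}\Big),\qquad\rho(\xi)=\frac1{2\pi}\log(1+\xi^{-2}),\qquad\int\rho=1.
\]
These data are smooth and independent of $\theta$. By Proposition \ref{key} (2), the solutions with $u_\theta(0)=q_\theta$ all satisfy \eqref{FSP} with the same
\[
\varphi=\gamma e^{-2i\Lambda_+\rho},\qquad\gamma=R^{-1}\Big(\frac{-i}{\xi+i}\Big).
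\]

It remains to show that $\varphi\in H^s$ for $s<1/2$. The function $\widehat\rho$ is a multiple of $(1-e^{-|x|})/|x|$, so $\|\delta_h\rho\|\le C|h|^{1/2}$. The estimates for $F_1$ and $F_3$ in Lemma \ref{lemLam}, applied to $\rho$ in $L^2$, then show that $\Lambda_+\rho$ exists a.e.\ and
\[
\|\delta_h\Lambda_+\rho\|\le C|h|^{1/2}\ell(h),\quad|h|\le1.
\]
Next, with $r=-i/(\xi+i)$, we have $\gamma=\sqrt\rho\,(r/|r|)\,e^{i\arg\Gamma(1+i\rho)}$. Since $\frac d{d\rho}\arg\Gamma(1+i\rho)=O(\log(2+\rho))$, it follows that $|\gamma|\le C\ell(\xi)^{1/2}$ and $|\gamma'|\le C\ell(\xi)/|\xi|$ for $\xi\neq0$. We use these bounds on $|\xi|>2|h|$, and $|\varphi|=\sqrt\rho$ on $|\xi|\le2|h|$, to obtain
\[
\|\delta_h\varphi\|\le C|h|^{1/2}\ell(h)^{3/2}.
\]
Hence $\varphi\in H^s$ for every $s<1/2$.\qed

\begin{thebibliography}{99}
\bibitem{ALMTW} M. Alexis, L. Lin, G. Mnatsakanyan, C. Thiele, J. Wang, \emph{Infinite quantum signal processing for arbitrary Szeg\H{o} functions}, arXiv:2407.05634.
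\bibitem{BC} R. Beals, R. Coifman, \emph{Scattering and inverse scattering for first order systems}, Comm. Pure Appl. Math. 37 (1984).
\bibitem{BD} R. Bessonov, S. Denisov, \emph{Sobolev norms of $L^2$-solutions to NLS}, arXiv:2211.07051.
\bibitem{BG} R. Bessonov, P. Gubkin, \emph{Direct and inverse spectral continuity for Dirac operators}, preprint (2025).
\bibitem{Car} R. Carles, \emph{Geometric optics and long range scattering for one-dimensional nonlinear Schr\"odinger equations}, Comm. Math. Phys. 220 (2001).
\bibitem{Chen} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.
\bibitem{DZ} P. Deift, X. Zhou, \emph{Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{FT} L. Faddeev, L. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.
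\bibitem{GV} J. Ginibre, G. Velo, \emph{Long range scattering and modified wave operators for some Hartree type equations III}, J. Differential Equations 175 (2001).
\bibitem{GM} O. Goubet, L. Molinet, \emph{Global attractor for weakly damped nonlinear Schr\"odinger equations in $L^2(\R)$}, Nonlinear Anal. 71 (2009).
\bibitem{HN} N. Hayashi, P. Naumkin, \emph{Domain and range of the modified wave operator for Schr\"odinger equations with a critical nonlinearity}, Comm. Math. Phys. 267 (2006).
\bibitem{HMP} R. Hryniv, Ya. Mykytyuk, P. Perry, \emph{Inverse scattering on the line for Schr\"odinger operators with Miura potentials, II}, arXiv:0910.0639.
\bibitem{Its} A. Its, \emph{Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations}, Soviet Math. Dokl. 24 (1981).
\bibitem{KM} M. Kawamoto, H. Mizutani, \emph{Modified wave operators for the defocusing cubic nonlinear Schr\"odinger equation in one space dimension with large scattering data}, arXiv:2506.01871.
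\bibitem{Nak} K. Nakanishi, \emph{Asymptotically-free solutions for the short-range nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 32 (2001).
\bibitem{Oza} T. Ozawa, \emph{Long range scattering for nonlinear Schr\"odinger equations in one space dimension}, Comm. Math. Phys. 139 (1991).
\bibitem{SW} J. Shen, Y. Wu, \emph{Modified wave operators for the critical long-range nonlinear Schr\"odinger equation}, arXiv:2611.31754.
\bibitem{TT} T. Tao, C. Thiele, \emph{Nonlinear Fourier analysis}, arXiv:1201.5129.
\bibitem{Tsu} Y. Tsutsumi, \emph{$L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups}, Funkcial. Ekvac. 30 (1987).
\bibitem{WW} E. Whittaker, G. Watson, \emph{A Course of Modern Analysis}, 4th ed., Cambridge, 1927.
\bibitem{ZM} V. Zakharov, S. Manakov, \emph{Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method}, Soviet Phys. JETP 44 (1976).
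\bibitem{Zhou} X. Zhou, \emph{$L^2$-Sobolev space bijectivity of the scattering and inverse scattering transforms}, Comm. Pure Appl. Math. 51 (1998).
\end{thebibliography}

\end{document}
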